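\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{fact}{Fact}[section]
\newtheorem{lemma}[fact]{Lemma}
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{corollary}[fact]{Corollary}
\newtheorem{example}[fact]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}_-}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Weyl}{{\mathsf W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\val}{val}

\begin{document}

\begin{abstract}
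For rational $\kappa$, the canonical differential form turns the KZ local
system of a simple Lie algebra into a variation of mixed Hodge structure.
We determine its weight filtration, its Hodge filtration and its Hodge
polynomial for every simple Lie algebra. In particular, we prove the
conjecture of Belkale and Fakhruddin that, for simple Weyl modules, the
weight filtration is dual to Andersen's filtration.
\end{abstract}

\title[The Mixed Hodge Structure of KZ Local Systems]{The Canonical
Differential Form and the Mixed Hodge Structure of the
Knizhnik-Zamolodchikov Local Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\noindent Keywords: canonical differential form, KZ equation, mixed
Hodge structure, Jantzen filtration, quantum group}

\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra, and let
$E=\Hom_\g(V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n},V_\nu)$ be a
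multiplicity space of finite dimensional modules. The canonical differential
form \cite{sv}, \cite{rsv} assigns to each $\psi\in E$ a logarithmic form
$\Omega_\psi$ of top degree in variables $t_1,\ldots,t_M$. The
Knizhnik-Zamolodchikov (KZ) connection with parameter $\kappa$ is the
Gauss-Manin connection on the cohomology classes
\begin{equation}\label{classes}
[\,\Phi(t,z)^{1/\kappa}\,\Omega_\psi(t,z)\,],
\end{equation}
where $\Phi$ is the master function. If $\kappa$ is rational and the
supports are chosen properly, these classes form a mixed Hodge structure
\cite{lo}, \cite{bbm}, \cite{bfm}. So $E$ carries a weight filtration $W$
and a Hodge filtration $F$. The problem is to describe them.

Ramadas \cite{ra} (for $sl_2$) and Belkale \cite{be} (for all $\g$) showed
that conformal blocks give classes of type $(M,0)$, which explains their
unitarity. Belkale, Fakhruddin and Mukhopadhyay \cite{bfm} proved that the
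Hodge polynomials of the spaces $E$ are the structure constants of a
deformation of the representation ring. They gave an algorithm computing
them in type $A$. Hodge structures on conformal blocks are also studied by
Godfard \cite{go}. Belkale and Fakhruddin \cite{bf} conjectured that, when
the quantum Weyl modules with highest weights $\lambda_j$ are simple, $W$ is
dual to Andersen's filtration \cite{an}. In type $A$ they proved that this
predicts the correct sum of the weights.

In this paper we describe both filtrations for every $\g$, all dominant
weights and all rational $\kappa>0$. (Negative $\kappa$ follows by duality.)
Both are read off from one Hermitian form on $E$,
$$
B_\sigma(\psi,\psi')\ =\ {\rm const}\cdot\int_{\CC^M}|\Phi|^{2\sigma}\,
\Omega_\psi\wedge\overline{\Omega_{\psi'}}\ ,
$$
continued meromorphically in $\sigma$. On conformal blocks this is the scalar
product of \cite{fgk}. The weight filtration is the filtration by the order
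of the pole of $B_\sigma$ at $\sigma=1/\kappa$ (Theorem \ref{weight}). The
Hodge filtration is determined by the zeros and poles of $B_\sigma$ between
$0$ and $1/\kappa$ (Theorem \ref{hodge}).

Next we show that the Kazhdan-Lusztig equivalence carries the inverse of
$B_\sigma$ to a multiple of the contravariant form of the quantum group.
Hence $W$ is dual to a Jantzen filtration, for arbitrary Weyl modules
(Theorem \ref{quantum}). For simple Weyl modules this is the conjecture of
Belkale and Fakhruddin. Finally, we compute the Hodge polynomials for all
$\g$ by a deformation of Weyl's character formula (Theorem \ref{numbers}).

Several ideas come from elsewhere. We use the residue and multiplication
rules for the canonical form in \cite[Section 5]{rsv}, and Deligne's fibre
functor for sheaves on $\CC^*$ \cite{ka}. The link between weights and
Jantzen filtrations goes back to Gabber, Beilinson and Bernstein \cite{bb}.
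A Hodge filtration appears as a Harder-Narasimhan filtration in the work of
Sabbah and Yu \cite{sy} on exponential twists, and Theorem \ref{hodge} is of
the same kind. Our wall-crossing argument follows the computation of
signatures by Vogan and Yee \cite{ye}, and its Hodge theoretic version by
Davis and Vilonen \cite{dv}.

Two questions are not settled here. We give no closed formula for the joint
dimensions of $\gr_F\gr^W$. Also, for non-simple Weyl modules \cite{bf}
proposes a description of $W$ through a spectral sequence, and we do not
compare it with Theorem \ref{quantum}.

\section{Roots, master functions and other conventions}

\subsection{The Lie algebra}
Let $\alpha_i$, $\varpi_i$ and $f_i$ ($1\le i\le r$) be the simple roots,
the fundamental weights and the Chevalley generators of $\n$. Long roots have
square $2$. We put $d_\alpha=(\alpha,\alpha)/2$ and $d_i=d_{\alpha_i}$. The
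Weyl group is $\Weyl$, its reflections are $r_\alpha$, and
$w\cdot\mu=w(\mu+\rho)-\rho$. Set
$$
a_\gamma(\mu)=(\mu+\rho,\gamma)-\tfrac12(\gamma,\gamma)
=\tfrac12\big(|\mu+\rho|^2-|\mu-\gamma+\rho|^2\big).
$$
We have $a_\gamma(\lambda)>0$ if $\gamma\ne0$ and $\lambda-\gamma$ is a weight
of $V_\lambda$. We also have $a_\gamma(0)>0$ if $\gamma$ is a positive root
which is not simple.

Fix dominant integral weights $\lambda_1,\ldots,\lambda_n,\nu$ with
$$
\beta=\textstyle\sum_j\lambda_j-\nu=\sum_ik_i\alpha_i,\qquad
k_i\in\ZZ_{\ge0},\qquad M=\sum_ik_i .
$$
Let $V=V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n}$. We regard
$E=\Hom_\g(V,V_\nu)$ as the space of functionals on $V$ of weight $\nu$ that
vanish on $\n V$.

\subsection{The master function}\label{master}
Attach a simple root $\alpha(a)$ to each $a\in\{1,\ldots,M\}$, using
$\alpha_i$ exactly $k_i$ times. The group $G_k=\prod\Sigma_{k_i}$ permutes
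the indices with equal roots. The {\em content} of a subset $S$ is
$\sum_{a\in S}\alpha(a)$. The master function is
$$
\Phi=\prod_{i<j}(z_j-z_i)^{-(\lambda_i,\lambda_j)}
\prod_{a,j}(t_a-z_j)^{(\alpha(a),\lambda_j)}
\prod_{a<b}(t_a-t_b)^{-(\alpha(a),\alpha(b))}.
$$
For fixed $z$, let $U\subset\CC^M$ be the complement of all the hyperplanes
$t_a=z_j$ and $t_a=t_b$. The fibre $\overline U$ of
$\overline{\mathcal M}_{0,n+1+M}\to\overline{\mathcal M}_{0,n+1}$ over
$(z,\infty)$ is a normal crossing compactification of $U$. Its boundary
divisors are $D(S,z_j)$, $D(S,\infty)$ and, for $|S|\ge2$, $D(S)$. On them the
points $t_a$, $a\in S$, collide with $z_j$, with $\infty$, or only with each
other. If $S$ has content $\gamma$, the orders of $\Phi$ along these divisors
are, respectively,
\begin{equation}\label{orders}
a_\gamma(\lambda_j),\qquad -a_\gamma(\nu+\gamma),\qquad a_\gamma(0).
\end{equation}

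\subsection{The canonical form}
Let $v_j\in V_{\lambda_j}$ be the highest vector, and write $f_{(a)}=f_i$ if
$\alpha(a)=\alpha_i$. Then $\Omega=\omega\,dt_1\wedge\ldots\wedge dt_M$, where
\begin{equation}\label{can}
\omega=\sum\ \bigotimes_{j=1}^n\
\frac{f_{(a_p)}\cdots f_{(a_1)}v_j}
{(t_{a_1}-z_j)(t_{a_2}-t_{a_1})\cdots(t_{a_p}-t_{a_{p-1}})}\ .
\end{equation}
The sum is over all ways to distribute $1,\ldots,M$ into $n$ ordered lists,
and $(a_1,\ldots,a_p)$ denotes the $j$th list. The form $\Omega$ is
skew-invariant under $G_k$. We put $\omega_\psi=\psi(\omega)$ and
$\Omega_\psi=\psi(\Omega)$.

\section{Twisted cohomology. The KZ variation}

Throughout, $s=1/\kappa$ is a positive rational number and $\sigma$ is a
complex variable. Let $\cL_\sigma$ be the local system on $U$ whose de Rham
complex is $\Phi^\sigma\Omega^\bullet_U$. We use Saito's theory of mixed Hodge
modules \cite{sa}. Local systems of finite order, such as $\cL_s$, are viewed
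as eigenspaces for cyclic covers and have type $(0,0)$.

Take an equivariant normal crossing compactification of $U$. Extend $\cL_s$
by zero across the divisors on which $\Phi$ has positive order, and by the
derived direct image across those on which it has negative order. Across the
divisors of order zero, use either the first extension or the second. This
gives two cohomology groups and a map $H^M_!\to H^M_*$. Let $\cH_s$ be the
skew-invariant part of its image.

\begin{theorem}\cite{sv}, \cite{lo}, \cite{bbm}, \cite{bfm}\label{known}
The mixed Hodge structure $\cH_s$ does not depend on the compactification.
The classes (\ref{classes}) define an isomorphism $E\to\cH_s$. It identifies
the flat sections of the Gauss-Manin connection with the solutions of
\begin{equation}\label{kz}
\frac{\partial\psi}{\partial z_i}
=\sigma\sum_{j\ne i}\frac{\psi\circ C_{ij}}{z_i-z_j}
\end{equation}
at $\sigma=s$. Here $C_{ij}$ is the Casimir tensor acting in the factors $i$
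and $j$.
\end{theorem}

This is the KZ variation of \cite{bfm}, \cite{bf}. Its {\em Hodge polynomial}
is $h_s(y)=\sum_p\dim\gr_F^p\cH_s\cdot y^p$.

\section{Properties of the canonical form}

We need two facts. One concerns the poles of $\Omega_\psi$, and the other its
behavior when two of the points $z_j$ collide.

\subsection{The poles}
The next lemma is the easy, large level case of the estimates in \cite{ra},
\cite{be}.

\begin{lemma}\label{poles}
If $\Omega_\psi$ has a pole along a boundary divisor of $\overline U$, then
$\Phi$ has positive order along that divisor.
\end{lemma}

\begin{proof}
Formula (\ref{can}) makes sense with arbitrary $x_a\in\n$ in place of
$f_{(a)}$ and arbitrary vectors in place of $v_j$. Up to sign, taking a
residue has the following effect.
\begin{itemize}
\item At $t_a=t_b$, the pair $x_a,x_b$ is replaced by its commutator.
\item At $t_a=z_j$, the element $x_a$ is applied to the $j$th vector.
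\item At $t_a=\infty$, the element $x_a$ is applied to the $V$-valued form in
the remaining variables.
\end{itemize}
All boundary strata are rational varieties. So a logarithmic form with a pole
along a divisor has a non-zero iterated residue at some zero-dimensional
stratum of that divisor. Let $\gamma$ be the content of $S$. For
$D(S,\infty)$, such a residue of $\Omega$ lies in $\n V$ and is killed by
$\psi$. For $D(S,z_j)$, it involves a vector of weight $\lambda_j-\gamma$ in
$V_{\lambda_j}$. For $D(S)$, it involves an element of $\n$ of weight
$-\gamma$. Now use (\ref{orders}).
\end{proof}

By the lemma, the integral
\begin{equation}\label{B}
B_\sigma(\psi,\psi')=\frac{1}{\pi^M\prod k_i!}\int_{\CC^M}|\Phi|^{2\sigma}\,
\omega_\psi\,\overline{\omega_{\psi'}}\ d^{2M}t
\end{equation}
converges for small $\sigma>0$. In local coordinates on $\overline U$ the
integrand is a smooth function times a product of powers, so $B_\sigma$
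extends meromorphically to $\CC$.

For small rational $\sigma>0$, the form $\Phi^\sigma\Omega_\psi$ is holomorphic
on a smooth compactification of a cyclic cover of $U$. Hence, up to a constant,
$B_\sigma$ is then the Hermitian intersection form on the image of
$H^M_c(U,\cL_\sigma)\to H^M(U,\cL_\sigma)$. In particular, for real $\sigma$
its value on two solutions of (\ref{kz}) does not depend on $z$.

\subsection{The multiplication of solutions}
Let $z_1<\ldots<z_n$ be real and put $u=z_2-z_1$. On a summand $V_\mu$ of
$V_{\lambda_1}\otimes V_{\lambda_2}$, the operator $C_{12}$ is the scalar
$$
c_{12}(\mu)=\tfrac12\big(|\mu+\rho|^2-|\lambda_1+\rho|^2-|\lambda_2+\rho|^2+|\rho|^2\big).
$$
We identify $\psi_\inn\in\Hom_\g(V_{\lambda_1}\otimes V_{\lambda_2},V_\mu)$
with the two-point solution $u^{\sigma c_{12}(\mu)}\psi_\inn$. Let $\psi_\out$
be a solution for the weights $\mu,\lambda_3,\ldots,\lambda_n$. Denote by
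$\psi_\out\circ\psi_\inn$ the solution of (\ref{kz}) of the form
$$
u^{\sigma c_{12}(\mu)}\big(\psi_\out(z_1,z_3,\ldots,z_n)(\psi_\inn\otimes1)+O(u)\big).
$$
These solutions are meromorphic in $\sigma$, and they span all solutions for
generic $\sigma$.

\begin{theorem}\label{product}
If $\psi_\inn$ and $\psi'_\inn$ take values in $V_\mu$ and $V_{\mu'}$, then
$$
B_\sigma(\psi_\out\circ\psi_\inn,\ \psi'_\out\circ\psi'_\inn)=
\delta_{\mu\mu'}\,B_\sigma(\psi_\out,\psi'_\out)\,B_\sigma(\psi_\inn,\psi'_\inn).
$$
The same holds for any other pair of adjacent points.
\end{theorem}

\begin{proof}
We may assume that $n\ge3$ and that $\sigma>0$ is small. The left side is
independent of $u$, and we compute its limit as $u\to0$.

The spaces $\overline U$ form a semistable family over the $u$-disc, and
$\Omega$ is a relative logarithmic form on it. The components $Y_S$ of the
central fibre are indexed by the sets $S$ of variables which collide with
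$z_1,z_2$. Two components meet only if their sets are nested. If $S$ has
content $\gamma$, then $\Phi$ has order $-c_{12}(\xi)$ along $Y_S$, where
$\xi=\lambda_1+\lambda_2-\gamma$. Its leading coefficient is the product of
the master functions for $(\lambda_1,\lambda_2)$ and for
$(\xi,\lambda_3,\ldots,\lambda_n)$.

A term of (\ref{can}) survives on $Y_S$ exactly when the elements of $S$ form
initial segments of the first two lists. The remaining parts of these two
lists now start from the same point. By the multiplication rule
\cite[Section 5]{rsv}, they add up to the coproduct of the one-point canonical
form. Thus $\Omega|_{Y_S}$ is the canonical form in the variables outside $S$,
with first module $V_{\lambda_1}\otimes V_{\lambda_2}$, in which the first
vector is replaced by the two-point canonical form in the variables of $S$.
That vector has weight $\xi$.

Let $\psi=\psi_\out\circ\psi_\inn$. We measure the orders of
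$\Phi^\sigma\Omega_\psi$ as those of a logarithmic form. If $\xi$ is not a
weight of $V_\mu$, the leading term on $Y_S$ vanishes, and the order is at
least $1-O(\sigma)$. If $\xi$ is a weight of $V_\mu$, the order is at least
$\sigma(c_{12}(\mu)-c_{12}(\xi))$, which is positive unless $\xi=\mu$. Along
the horizontal boundary divisors the order is positive by Lemma \ref{poles}.

So the integrand in (\ref{B}) decays like a positive power along every
boundary component, with one exception. If $\mu=\mu'$, it need not decay along
the components $Y_S$ with $\xi=\mu$, and these are pairwise disjoint. In a
chart $u_1\cdots u_p=u$, eliminate the coordinate along which there is no
decay, if there is one. Dominated convergence shows that the limit is the sum
of the integrals over the exceptional $Y_S$. Each of them is a product of two
integrals of type (\ref{B}). The number of the sets $S$ accounts for the
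factorials.
\end{proof}

\section{The weight filtration and the Hodge filtration}

We fix $z$ and identify $E$ with $\cH_s$ by Theorem \ref{known}.

\begin{theorem}\label{weight}
For $j\in\ZZ$, the subspace $W_{M+j}\cH_s$ consists of the values $\psi(s)$ of
the $E$-valued functions $\psi(\sigma)$, holomorphic at $s$, such that
$$(\sigma-s)^jB_\sigma(\psi(\sigma),\psi')$$
is holomorphic at $s$ for all $\psi'\in E$.
\end{theorem}

\begin{theorem}\label{hodge}
For $j\in\ZZ$, the subspace $F^{M-j}\cH_s$ consists of the values $\psi(s)$ of
the $E$-valued rational functions $\psi(\sigma)$ such that
\begin{itemize}
\item $\psi(\sigma)=O(\sigma^j)$ as $\sigma\to\infty$;
\item all finite poles of $\psi$ lie in the open interval $(0,s)$;
\item $B_\sigma(\psi(\sigma),\psi')$ has no poles in $(0,s)$, for all
$\psi'\in E$.
\end{itemize}
Moreover, $h_{s'}=h_s$ for all rational $s'<s$ close enough to $s$.
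\end{theorem}

\begin{example}\label{beta}\rm
Let $n=2$, $z=(0,1)$ and $\beta=\alpha_i$. Suppose that
$l_j=(\lambda_j,\alpha_i)>0$ for $j=1,2$. Then $E$ is spanned by a vector with
$\omega_\psi=1/(t(t-1))$, and
$$
B_\sigma(\psi,\psi)=\frac{\Gamma(l_1\sigma)\,\Gamma(l_2\sigma)\,\Gamma(1-(l_1+l_2)\sigma)}
{\Gamma(1-l_1\sigma)\,\Gamma(1-l_2\sigma)\,\Gamma((l_1+l_2)\sigma)}\ .
$$
The weight of $\cH_s$ is $1$ plus the order of the pole of this function at
$s$. Its Hodge index $p$ is $1$ plus the number of zeros minus the number of
poles in $(0,s)$.
\end{example}

\subsection{One Hodge module for all $\kappa$}
Choose an integer $D>0$ for which $f=\Phi^D$ is a $G_k$-invariant rational
function of $t$. It maps $U$ to $\CC^*$, with coordinate $x$. Let $\cN'$ be the
skew-invariant part of the image of
$$
{}^pH^0f_!\,\QQ_U[M]\ \to\ {}^pH^0f_*\,\QQ_U[M].
$$
The source has weights $\le M$ and the target has weights $\ge M$. So $\cN'$ is
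a pure Hodge module of weight $M$. It is self-dual by Poincar\'e duality.

For a perverse sheaf $K$ on $\CC^*$, let $H_{!*}(K)$ be the cohomology on
$\PP^1$ of its extension by zero at $0$ and by the direct image at $\infty$.
Define $H_{*!}(K)$ by exchanging the two points. These groups are concentrated
in degree $0$. Indeed, positive degrees vanish by Artin's theorem, and a
section of the sheaf $H^{-1}(K)$ which is zero near a puncture is zero. Hence
both functors are exact, cf.\ \cite{ka}. Compute $\cH_s$ on a compactification
on which $f$ extends to a morphism to $\PP^1$. Exactness gives an isomorphism
of mixed Hodge structures
\begin{equation}\label{mellin}
\cH_s=H_{!*}(\cN'\otimes x^{s/D}).
\end{equation}

The functor $H_{!*}$ kills local systems on $\CC^*$. Let $\cN$ be the sum of
the simple summands of $\cN'$ which are not local systems on $\CC^*$. Then
(\ref{mellin}) holds for $\cN$ as well.

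Let $\cM$ be the $\mathcal D$-module underlying $\cN$. We index its increasing
Hodge filtration so that $F_j\cM\cdot dx/x$ contributes to $F^{M-j}$. Then
$F_{-1}\cM=0$. Put $\theta=Dx\partial_x$, and let $\sigma$ act on $\cM$ as
$-\theta$. The $\CC[\sigma]$-module $\Gamma(\CC^*,\cM)$ has no torsion, since
an eigenvector of $\theta$ would generate a local system.

Let $\cM_s$ be the Deligne extension of $\cM$ to $\PP^1$ for which the
exponents of $x^{s/D}\cM_s$ lie in $(0,1]$ at $0$ and in $[0,1)$ at $\infty$.
Give it the filtration induced from $\cM$, and put
$\Gamma_s=\Gamma(\PP^1,\cM_s)$. The following facts are immediate from the
exponents.
\begin{enumerate}
\item[(a)] The complex $\theta+\tau:\cM_s\to\cM_s$ computes
$H_{!*}(\cN\otimes x^{\tau/D})$ for real $\tau\ge s$. It computes
$H_{*!}(\cN\otimes x^{\tau/D})$ for $\tau<s$.
\item[(b)] For $s<s'$, the quotients of $\cM_s$ and $\cM_{s'}$ by their
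intersection are finite dimensional, and the eigenvalues of $\sigma$ on them
lie in $[s,s')$. So $\Gamma_s$ and $\Gamma_{s'}$ have the same localizations
outside $[s,s')$.
\item[(c)] $\cM_s$ does not change if $s$ is slightly decreased.
\end{enumerate}

\subsection{The proofs of Theorems \ref{weight} and \ref{hodge}}

\begin{lemma}\label{free}
We have $H^1(\PP^1,F_j\cM_s)=0$ for all $j$. The module $\Gamma_s$ has a
$\CC[\sigma]$-basis $\{e_l\}$, with integers $j_l$, such that
$$
F_j\Gamma_s=\bigoplus_l\CC[\sigma]_{\le j-j_l}\,e_l .
$$
The image of $F_j\Gamma_s$ in $\Gamma_s/(\sigma-s)\Gamma_s=\cH_s$ is
$F^{M-j}\cH_s$.
\end{lemma}

\begin{proof}
By \cite{sa}, the subcomplexes $\theta+s:F_{j-1}\cM_s\to F_j\cM_s$ define the
Hodge filtration of (\ref{mellin}), and their spectral sequence degenerates.

The Rees module $R=\bigoplus_jF_j\cM_s\,\hbar^j$ is a graded module over the
polynomial ring in $\hbar$ and $\hbar(\theta+s)$. The derived reduction of
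$R\Gamma(\PP^1,R)$ modulo these two elements is the hypercohomology of the
graded de Rham complex. This is $\gr_F\cH_s$, placed in degree $0$. The
grading is bounded below. By the graded Nakayama lemma, $R\Gamma(\PP^1,R)$ is
therefore a free graded module placed in degree $0$. Set $\hbar=1$.
\end{proof}

\begin{lemma}\label{small}
For small $s_0>0$ we have $\Gamma_{s_0}=E[\sigma]$, filtered by degree. For
$s\ge s_0$, the resulting isomorphism
$E=\Gamma_{s_0}/(\sigma-s)\Gamma_{s_0}\to\cH_s$ is that of Theorem \ref{known}.
\end{lemma}

\begin{proof}
Let $Y\supset U$ be a smooth partial compactification on which $f$ is a proper
map to $\CC^*$. Since (\ref{B}) converges, $\Omega_\psi$ is holomorphic on
$Y$. So it is a section of the piece $F_0$ of ${}^pH^0f_*\QQ_Y[M]$. The
boundary $Y-U$ has dimension less than $M$ and does not contribute to $F_0$.
Hence the section lifts to ${}^pH^0f_!\QQ_U[M]$, and it defines
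$m_\psi\in\Gamma(\CC^*,F_0\cM)$.

By the convergence of (\ref{B}), the form $x^{s_0/D}m_\psi\,dx/x$ is square
integrable near $0$ and $\infty$ for the Hodge metric. Schmid's norm estimates
\cite{sc} give $m_\psi\in F_0\Gamma_{s_0}$.

For generic $\tau$, the class of $m_\psi$ at $\sigma=\tau$ is the class of
$\Phi^\tau\Omega_\psi$ in $H^M(U,\cL_\tau)$. Both classes are defined by
logarithmic de Rham complexes and are holomorphic in $\tau$. So they agree in
$H_{!*}$ for all $\tau\ge s_0$. At $\tau=s_0$, Theorem \ref{known} shows that
the $m_\psi$ map isomorphically to $\cH_{s_0}$. Hence all $j_l$ in Lemma
\ref{free} are zero, and $F_0\Gamma_{s_0}=E$.
\end{proof}

By (b), each $\Gamma_s$ is now a submodule of the space $E(\sigma)$ of rational
functions. Let $\cO$ be the ring of holomorphic germs at a point $\tau>0$, and
let $\cK$ be its field of fractions. The lattice $\Gamma_s\otimes\cO$ in
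$E\otimes\cK$ equals $\Lambda=E\otimes\cO$ for $0<s\le\tau$. For all $s>\tau$
it equals one and the same lattice $\Lambda'$.

\begin{lemma}\label{dual}
We have $\Lambda'=\{\psi\in E\otimes\cK:\ B_\sigma(\psi,E)\subset\cO\}$.
\end{lemma}

\begin{proof}
Regard $x^{\sigma/D}$ as a local system of $\cO$-modules. By (a),
$$
\Lambda=H_{!*}(\cN\otimes x^{\sigma/D}),\qquad
\Lambda'=H_{*!}(\cN\otimes x^{\sigma/D}).
$$
Verdier duality gives a perfect pairing between $\Lambda'$ and
$H_{!*}(\cN\otimes x^{-\sigma/D})$. The latter module is the complex conjugate
of $\Lambda$, because $\cN$ is defined over $\QQ$. So we get a perfect
sesquilinear pairing $\Lambda'\times\Lambda\to\cO$.

On $E\times E$ it is meromorphic in $\sigma$. At generic real $\sigma$ it is
the intersection form on the image of
$H^M_c(U,\cL_\sigma)\to H^M(U,\cL_\sigma)$. Hence the pairings for the various
$\tau$ glue to one meromorphic form along the positive real axis. For small
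rational $\sigma$ this form is a constant multiple of $B_\sigma$. So it is
that multiple everywhere.
\end{proof}

\noindent{\sl Proof of Theorem \ref{hodge}.}
By (b) and Lemma \ref{dual}, the last two conditions of the theorem define
exactly $\Gamma_s\subset E(\sigma)$. Call the least $j$ with $m\in F_j\cM$ the
level of a section $m$. By Lemma \ref{free}, multiplication by a polynomial
raises the level of $m\in\Gamma_s$ by the degree of that polynomial. Some
multiple of $m$ lies in $\Gamma_{s_0}$, where level and degree agree. So they
agree on $\Gamma_s$. Now apply Lemma \ref{free}. The last statement follows
from (c), since $h_s=\sum_ly^{M-j_l}$. \qed

\medskip

\noindent{\sl Proof of Theorem \ref{weight}.}
Take $\tau=s$, put $\eps=\sigma-s$, and let $s'$ be slightly larger than $s$.
The spaces
$$
\Psi_0=\cM_{s'}/(\cM_s\cap\cM_{s'}),\qquad
\Psi_\infty=\cM_s/(\cM_s\cap\cM_{s'})
$$
are the unipotent nearby cycles of $K=\cN\otimes x^{s/D}$ at $0$ and $\infty$.
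On them $\eps$ is a non-zero multiple of the logarithm of the monodromy.

By Lemma \ref{free}, the maps $\Gamma_{s'}\to\Psi_0$ and
$\Gamma_s\to\Psi_\infty$ have the same cokernel
$H^1(\PP^1,\cM_s\cap\cM_{s'})$. Its reduction modulo the nilpotent operator
$\eps$ is $H^1_c(\CC^*,K)$, which is zero because $K$ has no constant summand.
Therefore
$$
\Psi_0=\Lambda'/(\Lambda\cap\Lambda'),\qquad
\Psi_\infty=\Lambda/(\Lambda\cap\Lambda').
$$

Compare the extension in (\ref{mellin}) with the intermediate extension of
$K$. This gives maps
$$
\ker(\eps|\Psi_0)\ \hookrightarrow\ \cH_s=\Lambda/\eps\Lambda\
\twoheadrightarrow\ (\Psi_\infty/\eps\Psi_\infty)(-1),
$$
whose middle homology is pure of weight $M$. The second map is the projection.
The first sends the class of $m\in\Lambda'$ to $\eps m$. The weight
filtrations of $\Psi_0$ and $\Psi_\infty$ are the monodromy filtrations
centered at $M-1$ \cite{sc}, \cite{sa}. So a Jordan block of size $l$
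contributes the weight $M-l$ if it belongs to $\Psi_0$, and the weight $M+l$
if it belongs to $\Psi_\infty$.

Thus for $j\ge0$, the space $W_{M+j}$ is the preimage of the image of
$\ker(\eps^j|\Psi_\infty)$. For $j<0$, it is the image of
$\eps^{-j-1}\ker(\eps^{-j}|\Psi_0)$. In both cases it is the image of
$\Lambda\cap\eps^{-j}\Lambda'$ in $\Lambda/\eps\Lambda$. Lemma \ref{dual}
finishes the proof. \qed

\section{The weight filtration and the quantum group}

In this section $\cO$ is the ring of germs at $s$, and $\eps=\sigma-s$.
Consider Lusztig's quantum group over $\cO$ with parameters
$q_i=\exp(-\pi\sqrt{-1}\,d_i\sigma)$. Let $\Delta(\lambda)$ and
$\nabla(\lambda)$ be its Weyl and dual Weyl modules, and put
$$
T=\Hom\big(\Delta(\lambda_1)\otimes\ldots\otimes\Delta(\lambda_n),\nabla(\nu)\big).
$$
Normalize the contravariant forms to be $1$ on the highest vectors, and use
the product forms on tensor products. Over $\cK$ we have
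$\Delta(\nu)=\nabla(\nu)$, and the formula
$(\varphi,\varphi')=\varphi\circ\varphi'^{\,t}$ defines a non-degenerate
symmetric $\cK$-valued form on $T$. Its Jantzen filtration is
$$
T^j=\text{the image of }\{\varphi\in T:(\varphi,T)\subset\eps^j\cO\}
\text{ in }T/\eps T,\qquad j\in\ZZ .
$$

Let $z_1<\ldots<z_n$ be real. The solutions of (\ref{kz}) with $\sigma$
replaced by $-\sigma$ are the morphisms $V\to V_\nu$ in Drinfeld's tensor
category over $\cK$. Kazhdan and Lusztig \cite{kl} construct their functor
with coefficients analytic in the level. At every $\kappa$ for which it is an
equivalence, it has the following property.

\medskip
\noindent{\bf (KL)} {\em There is a monoidal equivalence over $\cK$ from
Drinfeld's category to the category of modules of the quantum group. It sends
$V_\lambda$ to $\Delta(\lambda)\otimes\cK$, and it maps the lattice of
$E\otimes\cO$-valued solutions onto $T$.}
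\medskip

The classical contravariant pairing $\psi\circ\psi'^{\,t}$ of a solution for
$\sigma$ with a solution for $-\sigma$ is independent of $z$. So (KL)
identifies $T$ with the dual of $\Lambda$, and $\cH_s$ with the dual of
$T/\eps T$. Property (KL) is used only in this section.

\begin{theorem}\label{quantum}
Assume {\rm (KL)}. Let $M_s$ be the sum of the $k_i$ over all $i$ with
$sd_i\notin\ZZ$. Then for all dominant $\lambda_1,\ldots,\lambda_n,\nu$ and
all $j\in\ZZ$,
$$
W_{M_s+j}\,\cH_s\ =\ (T^{j+1})^\perp .
$$
\end{theorem}

\begin{corollary}{\rm (The conjecture of Belkale and Fakhruddin.)}
Suppose that at $\sigma=s$ all $q_i^2\ne1$ and all $\Delta(\lambda_j)$ are
simple. Then, under the Kazhdan-Lusztig equivalence, the weight filtration of
$\cH_s$ is the dual of Andersen's filtration, shifted by $M$. In particular,
all weights of $\cH_s$ are at least $M$.
\end{corollary}

\begin{proof}
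Here $M_s=M$, and $Q=\bigotimes\Delta(\lambda_j)$ is a tilting module with a
unimodular contravariant form. Transposition identifies $T$ with
$\Hom(\Delta(\nu),Q)$. It turns our form into the composition pairing
$\Hom(Q,\nabla(\nu))\times\Hom(\Delta(\nu),Q)\to\cO$. By definition,
Andersen's filtration \cite{an} is the Jantzen filtration of this pairing.
\end{proof}

\noindent{\sl Proof of Theorem \ref{quantum}.}
For real $z$ and $\sigma$, the form $B_\sigma$ is real on the real form of $E$
given by the Chevalley generators. Extend it bilinearly from that real form.
This does not affect Theorems \ref{product} and \ref{weight}. Let $B^{-1}$ be
the inverse form on $T\otimes\cK$. Define an automorphism $A$ of $T\otimes\cK$
by $B^{-1}(\varphi,\varphi')=(A\varphi,\varphi')$.

The classical and the quantum contravariant forms are multiplicative under
composition, by Schur's lemma. The form $B_\sigma$ is multiplicative by
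Theorem \ref{product}. Hence
$$
A(\varphi_\out\circ\varphi_\inn)=A(\varphi_\out)\circ A(\varphi_\inn)
$$
for every adjacent pair of factors. The operators $A$ for $n=2$ form an
automorphism of the tensor product functor. The displayed identity for $n=3$
says that this automorphism is an invariant $2$-cocycle.

Neshveyev and Tuset \cite{nt} proved the following for complex $q$ not a root
of unity: every invariant $2$-cocycle is the product of the coboundary of a
central element and a $2$-cocycle on the finite group (weight
lattice)/(root lattice). We apply this after embedding the field $\cK$ into
$\CC$. It follows that each $A$ is a scalar.

Extend the valuation $\val:\cK^*\to\ZZ$ to a homomorphism $\CC^*\to\QQ$. A
$\QQ$-valued cocycle on a finite group is a coboundary. So there is a function
$\zeta$ on the dominant weights such that, for all $n$,
$$
\val A=\textstyle\sum_j\zeta(\lambda_j)-\zeta(\nu).
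$$
For $\beta=0$ both forms are unimodular. Hence $\zeta$ is additive, and
$\val A=\zeta(\beta)$.

Now take $n=2$, $\lambda_1=\lambda_2=\varpi_i$ and $\beta=\alpha_i$. Up to a
unit, the quantum form on a generator of $T$ is $q_i+q_i^{-1}$. By Example
\ref{beta}, the form $B^{-1}$ is
$\sin(2\pi d_i\sigma)/\sin^2(\pi d_i\sigma)$ up to a unit. So
$\zeta(\alpha_i)=-\val\sin(\pi d_i\sigma)$. In general, therefore,
$\val A=M_s-M$.

Choose a $B_\sigma$-orthogonal basis $\{\psi_l\}$ of $\Lambda$, and let
$B_\sigma(\psi_l,\psi_l)$ have valuation $-j_l$. By Theorem \ref{weight}, this
basis splits $W$, and $\psi_l$ has weight $M+j_l$. The dual basis splits
$T^\bullet$, and its $l$th vector has degree $M+j_l-M_s$. \qed

\section{The Hodge polynomials for all simple Lie algebras}

By Theorem \ref{hodge}, the polynomial $h_s$ does not change if $s$ is slightly
decreased. We may therefore assume that the denominator of $s$ is as large as
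we wish in terms of $\g$, the $\lambda_j$ and $M$. We do so in this section.

For a positive root $\alpha$ and an integer $m\ge0$, consider the hyperplanes
$$
s(\mu+\rho,\alpha)-m\,sd_\alpha\ \in\ \ZZ
$$
in the space of real weights $\mu$. We call them {\em mirrors} if $m=0$, and
{\em walls of type $(\alpha,m)$} if $m>0$. The two sides of such a hyperplane
at $\mu$ are denoted by $\mu^\pm$, with $\mu^+$ on the side to which $\rho$
points. At a point of discontinuity, a piecewise constant function is given
its value at $\mu-\epsilon\rho$ for small $\epsilon>0$. Put $y=v^2$ and
$$
b(\mu)=\sum_{\alpha>0}\lfloor s(\mu+\rho,\alpha)\rfloor,\qquad
G\Big(\sum k_i\alpha_i\Big)=\sum k_i\lceil sd_i\rceil .
$$
For $s<1$ we have $G(\beta)=M$. All series in the variables $e^{-\alpha_i}$
are truncated at a fixed height, at least $M$. Walls with $m\alpha$ above that
height are ignored.

\begin{theorem}\label{numbers}
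{\rm (i)} There is a function
$$
X(\mu)=v^{b(\mu)}e^\mu\Big(1+\sum_{\gamma>0}x_\gamma(\mu)e^{-\gamma}\Big),
\qquad x_\gamma(\mu)\in\ZZ[v^{\pm1}],
$$
whose coefficients $x_\gamma$ are locally constant off the walls, and such that
$$
X(\mu^+)-X(\mu^-)=(v-v^{-1})\,X(\mu-m\alpha)
$$
at a general point of each wall of type $(\alpha,m)$. It is unique up to
multiplication by a constant series.

{\rm (ii)} Put $A_\lambda=\sum_{w\in\Weyl}(-v)^{-\ell(w)}X(w\cdot\lambda)$, and
expand
$$
A_{\lambda_1}\cdots A_{\lambda_n}\,A_0^{1-n}=\sum_\mu c_\mu(v)\,X(\mu).
$$
Then the Hodge polynomial of the KZ variation is
$$
h_s(v^2)\ =\ v^{\,2G(\beta)+b(\nu)-\sum_jb(\lambda_j)+(n-1)b(0)}\ c_\nu(v).
$$
\end{theorem}

To compute $X$, set all $x_\gamma$ to zero at one point and follow a path from
that point. The jumps of $x_\gamma$ involve only coefficients of smaller
height, so the computation is finite. At $v=1$, part (ii) is Weyl's formula
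for $\dim E$.

\begin{example}\rm
Let $\g=sl_3$, and let $\lambda_1=\lambda_2=\nu$ be the highest root, so that
$M=2$. For $1/\kappa$ in the five intervals $(\frac{j}{5},\frac{j+1}{5}]$,
$j=0,\ldots,4$, the Hodge polynomials are
$$
2y^2,\qquad y^2+y,\qquad y^2+1,\qquad y+1,\qquad 2 .
$$
\end{example}

\begin{example}\rm
For any $\g$, let $n=2$ and $\nu=\lambda_1+\eta$, where $\eta\in\Weyl\lambda_2$
and $\lambda_1$ is deep in the dominant chamber. Then $h_s=y^p$, where
$$
p=G(\beta)+\sum_{\alpha>0,\ (\eta,\alpha)<0}
\big(\lfloor s(\nu+\rho,\alpha)\rfloor-\lfloor s(\lambda_1+\rho,\alpha)\rfloor\big).
$$
This is a restatement of Lemma \ref{monomials} below.
\end{example}

\subsection{Arbitrary highest weights}
For a complex of mixed Hodge structures with an action of $G_k$, let $\chi_y$
denote $\sum(-1)^iy^p\dim\gr^p_FH^i$, taken on the skew-invariant part.

Replace the $\lambda_j$ by arbitrary rational weights $\mu_j$, and put
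$\nu=\sum\mu_j-\beta$. Take the intermediate extension of $\cL_s[M]$ across the
diagonals, and extend it by zero across the hyperplanes $t_a=z_j$. Call the
result $\cJ$, and define
$$
P(\mu_1,\ldots,\mu_n;\nu)=y^{-G(\beta)}\chi_y\,R\Gamma(\CC^M,\cJ).
$$
We underline $\mu_j$ to indicate that the intermediate extension is also taken
across the hyperplanes $t_a=z_j$. An entry $\underline0$ may simply be
omitted. For $n=1$ the sheaf is conic, so its cohomology is its stalk at the
vertex. Hence $P(\mu;\nu)=\delta_{\mu\nu}$.

We use the following theorem of \cite[Part II]{bfs}; see also \cite{ks}. Let
$n=1$, and let $L_q(\mu)$ be the irreducible highest weight module of the
quantum group at $\sigma=s$. Consider the stalk of the full intermediate
extension at the vertex. Its skew-invariant part in degree $-i$ is the
component of weight $\mu-\beta$ of $\Tor_i^{\mathfrak f}(\CC,L_q(\mu))$. Here
$\mathfrak f$ is the free algebra modulo the radical of Lusztig's form. The
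denominator of $s$ is large, so in the degrees we use, $\mathfrak f=U_q(\n)$
and Kostant's theorem on homology holds.

\begin{lemma}\label{bgg}
For dominant integral $\lambda$ there are integers $p(\lambda,w)$, with
$p(\lambda,1)=0$, such that
$$
P(\underline\lambda,\ldots;\nu)=\sum_{w\in\Weyl}(-1)^{\ell(w)}y^{p(\lambda,w)}
P(w\cdot\lambda,\ldots;\nu).
$$
\end{lemma}

\begin{proof}
Stratify $\CC^M$ by the set of variables equal to $z_1$. Let this set have
content $\gamma$. Along its stratum the sheaf is locally a product. So its
restriction is the one-point stalk for $(\lambda,\gamma)$, tensored with the
sheaf for the weight $\lambda-\gamma$ in the other variables. By Kostant's
theorem, the skew-invariant part of the stalk vanishes unless
$\lambda-\gamma=w\cdot\lambda$. In that case it is a line in degree $-\ell(w)$.
\end{proof}

\begin{lemma}\label{clean}
Suppose that $sa_\gamma(\nu+\gamma)\notin\ZZ$ for $0<\gamma\le\beta$. Then $P$,
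with any of its entries underlined, has non-negative coefficients. For dominant
integral weights we have
$h_s=y^{G(\beta)}P(\underline{\lambda_1},\ldots,\underline{\lambda_n};\nu)$.
\end{lemma}

\begin{proof}
Consider a perverse subquotient of the extension of $\cL_s[M]$ to $\CC^M$,
either by zero or by the direct image. By (\ref{orders}), it has non-trivial
scalar monodromy under the rotation of any set of variables around $\infty$.
So its two extensions to $(\PP^1)^M$ coincide. By Artin's theorem, its
cohomology lies in degree $0$. This proves the first claim.

It also shows that $H^0$ is exact on these subquotients. So the cohomology of
the intermediate extension is the image of $H^M_c(U,\cL_s)\to H^M(U,\cL_s)$.
For dominant weights the hypothesis holds, because $a_\gamma(\nu+\gamma)>0$ and
the denominator of $s$ is large. For the same reason, the skew-invariant part
of this image is $\cH_s$.
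\end{proof}

Let $\mu$ be a general point of a hyperplane $sa_\gamma(\mu)\in\ZZ$. Distinct
$\gamma$ below the truncation height give distinct hyperplanes, again because
the denominator of $s$ is large. The one-point sheaf for $(\mu,\gamma)$ then
descends to a perverse sheaf on the torus
$(\CC^*)^{{\rm ht}\,\gamma}/\CC^*$. As in Lemma \ref{clean}, it extends cleanly
to the projective space, and its cohomology is a single group $H$ in degree
$0$. Put $C(\mu)=y^{-G(\gamma)}\chi_y(H)$.

\begin{lemma}\label{rank}
If $\gamma=m\alpha$ and $\mu$ lies on a wall of type $(\alpha,m)$, then
$C(\mu)$ is a power of $y$. Otherwise $C(\mu)=0$.
\end{lemma}

\begin{proof}
The stalk of the intermediate extension at the vertex is $H$, placed in degree
$-1$. So the skew-invariant part of $H$ is a component of
$\Tor_1(\CC,L_q(\mu))$. The quantum Shapovalov determinant \cite{dk} in degree
$\beta$ vanishes only on walls. On a wall of type $(\alpha,m)$ it vanishes to
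the order given by Kostant's partition function of $\beta-m\alpha$. So, below
the truncation height, $L_q(\mu)$ is the Verma module if $\mu$ is on no wall.
At a general point of the wall, it is the quotient of the Verma module by a
Verma submodule with highest weight $\mu-m\alpha$.
\end{proof}

\begin{lemma}\label{crossing}
Fix $\beta$ and $n\ge2$. The function $P$ does not change when some of the
$\mu_j$ move slightly in the direction $-\rho$. It is locally constant except
for the following jumps. If $\mu_1$ crosses a wall of type $(\alpha,m)$, then
$$
P(\mu_1^+,\ldots;\nu)-P(\mu_1^-,\ldots;\nu)=(y-1)\,C(\mu_1)\,P(\mu_1-m\alpha,\ldots;\nu),
$$
and likewise for the other $\mu_j$. If $\nu+m\alpha$ crosses such a wall, then
$$
P(\ldots;\nu^+)-P(\ldots;\nu^-)=-(y-1)\,C(\nu+m\alpha)\,P(\ldots;\nu+m\alpha).
$$
\end{lemma}

\begin{proof}
Stratify $(\CC-\{z_1,\ldots,z_n\})^M$ by the coincidences among the
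coordinates. Each stratum is a space of the same kind as $U$. On it the
cohomology sheaves of $\cJ$ have scalar monodromy of finite order. So their
weight graded pieces are the rank one local system defined by $\Phi^s$,
tensored with constant Hodge structures. These constant structures do not
depend on the $\mu_j$. Since $\chi_y$ is additive, we can treat the strata
separately, keeping track of their stabilizers in $G_k$.

Compactify a stratum as in Section \ref{master}. Its contribution to $\gr_F^p$
is the cohomology of $\Omega^p(\log)\otimes\overline\cL$. Here $\overline\cL$
is the Deligne extension with exponents in $[0,1)$ on the divisors
$D(S,\infty)$, and in $(0,1]$ on the others. By (\ref{orders}), this line
bundle does not change under a small move in the direction $-\rho$. It changes
only when some $sa_\gamma(\mu_j)$ or $sa_\gamma(\nu+\gamma)$ passes an integer.

When $sa_\gamma(\mu_1)$ increases through an integer, $\overline\cL$ is
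replaced by $\overline\cL(D_\gamma)$. Here $D_\gamma$ is the disjoint union of
the divisors $D(S,z_1)$ with $S$ of content $\gamma$. By the residue sequence,
the restriction of $\Omega^p(\log)$ to $D_\gamma$ is an extension of
$\Omega^{p-1}_{D_\gamma}(\log)$ by $\Omega^p_{D_\gamma}(\log)$. So, with the
perverse normalization of degrees, $\chi_y$ jumps by $(y-1)$ times the
$\chi_y$ of the open part of $D_\gamma$.

Each component of $D_\gamma$ is a product. One factor parametrizes the
colliding points up to scaling, and the other parametrizes the remaining
points. The limit of $\cJ$ on it is the external product of the sheaf defining
$H$ and the sheaf $\cJ$ for the weight $\mu_1-\gamma$. Sum over the strata,
take skew-invariants, and use Lemma \ref{rank}. This gives the first formula.

At $\infty$ the argument is the same. The exponent is $-sa_\gamma(\nu+\gamma)$,
which changes the sign.
\end{proof}

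\subsection{Characters}

\begin{lemma}\label{characters}
There are series $[\mu]=e^\mu(1+\sum_{\gamma>0}x_\gamma(\mu)e^{-\gamma})$, with
coefficients locally constant off the walls, such that
\begin{equation}\label{jump}
[\mu^+]-[\mu^-]=(y-1)\,C(\mu)\,[\mu-m\alpha]
\end{equation}
on the walls of type $(\alpha,m)$. They are unique up to a constant factor. Put
$$
\chi_\lambda=\sum_w(-1)^{\ell(w)}y^{p(\lambda,w)}[w\cdot\lambda],
$$
and fix the factor by $\chi_0=1$. Then
\begin{equation}\label{mult}
[\mu_1]\cdots[\mu_n]=\sum_\nu P(\mu_1,\ldots,\mu_n;\nu)\,[\nu].
\end{equation}
The same holds with $\chi_{\mu_j}$ on the left for each underlined dominant
integral entry $\mu_j$ on the right.
\end{lemma}

\begin{proof}
We construct $x_\gamma$ by induction on $\gamma$. Its jumps are prescribed.
The space of weights is simply connected, so it is enough to find $x_\gamma$
near each point $\mu_0$.

Choose a generic $\mu'$ and form the unitriangular matrix
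$$
Z(\mu)=\big(P(\mu-\delta,\mu';\mu+\mu'-\delta')\big)_{0\le\delta,\delta'\le\gamma}.
$$
Near $\mu_0$ only the jumps in the first weight occur. So across each wall,
$Z$ is multiplied by the same matrix that (\ref{jump}) prescribes for the
column $x=(x_{\gamma-\delta}(\mu-\delta))_\delta$. The entries of $Z^{-1}x$
with $\delta>0$ are already defined, and they are constant near $\mu_0$.
Declaring the entry with $\delta=0$ to be constant defines $x_\gamma$.
Uniqueness follows by induction on the height.

Let $n\ge2$. On the right side of (\ref{mult}), the jumps of the series $[\nu]$
cancel the second kind of jumps in Lemma \ref{crossing}. So the right side
satisfies (\ref{jump}) in each $\mu_j$. By induction on the height, it equals
the left side times a constant series $\epsilon_n$. Clearly $\epsilon_1=1$.
Inserting $\underline0$ and using Lemma \ref{bgg}, we get
$\epsilon_{n+1}\chi_0=\epsilon_n$. Hence all $\epsilon_n=1$. The last claim is
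Lemma \ref{bgg}.
\end{proof}

\subsection{The proof of Theorem \ref{numbers}}
It remains to find the monomials $C(\mu)$ and $y^{p(\lambda,w)}$. Write
$$
\chi_\lambda[\mu]=\sum_\nu P_\lambda(\mu,\nu)[\nu].
$$
At $y=1$ there are no jumps, and $\chi_\lambda$ is the character of
$V_\lambda$. By Lemma \ref{clean}, the coefficients of $P_\lambda(\mu,\nu)$ are
non-negative. Hence $P_\lambda(\mu,\nu)=0$ if $\nu-\mu$ is not a weight of
$V_\lambda$, and it is a power of $y$ if $\nu-\mu\in\Weyl\lambda$.

Let $\delta(\mu,\nu)$ be the number of mirrors separating $\mu$ from $\nu$. It
is invariant under the reflections in the mirrors.

\begin{lemma}\label{monomials}
On a wall of type $(\alpha,m)$ we have $C(\mu)=v^{b(\mu-m\alpha)-b(\mu)-1}$.
For $\nu-\mu\in\Weyl\lambda$ we have
$P_\lambda(\mu,\nu)=v^{b(\nu)-b(\mu)-\delta(\mu,\nu)}$.
\end{lemma}

\begin{proof}
The argument uses weights of bounded size, and we raise the truncation height
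accordingly.

Fix a mirror orthogonal to $\alpha$, and denote the reflection in it by $*$.
Let $\mu$ be general with $\mu-\mu^*=m\alpha$, where $m\in\ZZ$. Let
$\eta=\nu-\mu$ be integral, and write $\nu^*-\nu=m'\alpha$. Then
$m+m'=-\langle\eta,\alpha^\vee\rangle$. Put $C(\mu)=0$ if $m\le0$, and
$C(\nu^*)=0$ if $m'\le0$. Let $P_\lambda^\pm$ be the values on the two sides
when $\mu$ and $\nu$ move together. Then (\ref{jump}) gives
\begin{equation}\label{J}
P^+_\lambda(\mu,\nu)-P^-_\lambda(\mu,\nu)=(y-1)\big(C(\mu)P^-_\lambda(\mu^*,\nu)
-C(\nu^*)P^+_\lambda(\mu,\nu^*)\big),
\end{equation}
and $P_\lambda$ has no other jumps.

Let $\eta\in\Weyl\lambda$, and differentiate (\ref{J}) at $y=1$. The weights
$\nu-\mu^*$ and $\nu^*-\mu$ are exchanged by $r_\alpha$. They occur in
$V_\lambda$ only if $mm'\ge0$. So the exponent of $y$ in $P_\lambda$ jumps by
$1$ if $m>0=m'$, by $-1$ if $m'>0=m$, and by $0$ otherwise. The function
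$(b(\nu)-b(\mu)-\delta(\mu,\nu))/2$ has the same jumps. Therefore
$$
P_\lambda(\mu,\nu)=v^{b(\nu)-b(\mu)-\delta(\mu,\nu)+c(\eta)}
$$
with a constant $c(\eta)$. For dominant $\eta$ we have $P_\lambda=1$ and
$c(\eta)=0$. For $m>0$, write $C(\mu)=v^{b(\mu^*)-b(\mu)-1+c'}$.

First take $m>0=m'$. Then (\ref{J}) says that
$P^-_\lambda(\mu,\nu)=C(\mu)P^-_\lambda(\mu^*,\nu)$. Also
$\delta(\mu,\nu^-)=\delta(\mu^*,\nu^-)+1$. Hence
\begin{equation}\label{cc}
c'=c(\eta)-c(r_\alpha\eta)\qquad\text{whenever }\langle\eta,\alpha^\vee\rangle=-m .
\end{equation}
In particular, $c'=c'(\alpha,m)$ depends only on the type of the wall.

Next take $m'>m>0$ and $\nu^*-\mu\in\Weyl\lambda$. Then $\nu-\mu$ is not a
weight of $V_\lambda$, so the right side of (\ref{J}) vanishes. Together with
(\ref{cc}), this gives
$$
c'(\alpha,m')=c'(\alpha,m)+c'(\alpha,m'-m).
$$

For the type $(\alpha_i,1)$, the group $H$ is the cohomology of a point. So
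$C(\mu)=y^{-\lceil sd_i\rceil}$. The reflection $r_{\alpha_i}$ permutes the
other positive roots, and their sum is orthogonal to $\alpha_i$. Hence
$b(\mu)-b(\mu^*)=2\lceil sd_i\rceil-1$, and $c'(\alpha_i,1)=0$.

It follows that $c'(\alpha_i,m)=0$ for all $m$. By (\ref{cc}), the function $c$
is $\Weyl$-invariant, so $c=0$. By (\ref{cc}) again, $c'=0$ for all roots.
\end{proof}

Put $X(\mu)=v^{b(\mu)}[\mu]$. Lemmas \ref{characters} and \ref{monomials} give
part (i) of Theorem \ref{numbers}. They also show that for
$\nu-\mu\in\Weyl\lambda$, the coefficient of $X(\nu)$ in $\chi_\lambda X(\mu)$
is $v^{-\delta(\mu,\nu)}$.

\begin{lemma}\label{weyl}
We have $\chi_\lambda=v^{-b(\lambda)}A_\lambda$.
\end{lemma}

\begin{proof}
Write $\chi_\lambda=\sum_wg_w(\lambda)X(w\cdot\lambda)$, where
$g_1(\lambda)=v^{-b(\lambda)}$. Since $\chi_0=1$,
$$
\chi_\lambda=\sum_{w'}g_{w'}(0)\,\chi_\lambda X(w'\cdot0).
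$$
We compare coefficients using a standard fact. If $\xi$ is dominant, then
$|w\xi-w'\rho|\ge|\xi-\rho|$, with equality only if $w'\xi=w\xi$.

Take $\xi=\lambda+\rho$. Only $w'=w$ contributes to the coefficient of
$X(w\cdot\lambda)$. So $g_w(\lambda)=g_w(0)v^{-\delta(0,\lambda)}$, and it is
enough to find the $g_w(0)$.

Take $\lambda$ in the orbit of $-\varpi_i$, and $\xi=\rho-\varpi_i$. Let
$\ell(wr_{\alpha_i})>\ell(w)$ and $\nu=w\cdot(-\varpi_i)$. The weight
$\nu+\rho$ is singular, so $X(\nu)$ does not occur in $\chi_\lambda$. Only
$w'=w$ and $w'=wr_{\alpha_i}$ contribute to its coefficient. The point $\nu$
lies on one mirror, whose reflection exchanges $w\cdot0$ and
$wr_{\alpha_i}\cdot0$. The latter is on the same side as $\nu^-$. So
$$
\delta(w\cdot0,\nu^-)=\delta(wr_{\alpha_i}\cdot0,\nu^-)+1,
$$
and hence $g_{wr_{\alpha_i}}(0)=-v^{-1}g_w(0)$.
\end{proof}

By Lemmas \ref{clean} and \ref{characters}, the coefficient of $[\nu]$ in
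$\chi_{\lambda_1}\cdots\chi_{\lambda_n}$ is $y^{-G(\beta)}h_s$. By Lemma
\ref{weyl}, this is part (ii) of Theorem \ref{numbers} for the normalization
$A_0=v^{b(0)}$. The coefficients $c_\mu(v)$ do not change when $X$ is
multiplied by a constant series, so (ii) holds for every normalization. \qed

\end{document}
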